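\documentclass[10pt,reqno]{article}
\usepackage{amssymb,amsmath,amsthm,bm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newcommand{\ep}{\epsilon}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bJ}{\mathbf{J}}
\newcommand{\bY}{\mathbf{Y}}
\newcommand{\bXi}{\bm{\Xi}}
\newcommand{\Bx}{\mathbf{x}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\sM}{\mathsf{M}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\fm}{\mathfrak{m}}
\numberwithin{equation}{section}

\begin{document}

\title{Near cloaking of large objects for the full Maxwell equations with two fixed dielectrics}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that near cloaking for the full Maxwell equations requires neither degenerate, nor anisotropic, nor magnetic materials. Given finitely many frequencies and numbers $0<\theta<1$ and $\beta>0$, we fix two isotropic, lossless, nonmagnetic dielectrics with permittivities larger than that of the vacuum. For every large $R$, we arrange them in finitely many concentric layers, with vacuum gaps, between a perfectly conducting sphere of radius about $\theta R$ and the sphere of radius $R$. At each of the given frequencies, the scattering amplitude of the coated conductor is at most $e^{-\beta R}$. The materials do not depend on $R$, and the exponential order is optimal. More generally, all phase shifts of order up to any fixed multiple of $R$ can be prescribed, with the same accuracy.
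\end{abstract}

\section{Introduction}

A cloak is a coating which removes the scattered field of whatever it encloses. The best known designs come from transformation optics \cite{GLU,PSS,Leo}. They need an anisotropic permittivity and an anisotropic permeability, both of which degenerate at the inner surface. Regularizing the transformation gives near cloaks \cite{KOVW,BL}, and lamination removes the anisotropy \cite{GKLU,GL}. In these schemes the contrast of the materials tends to infinity as the visibility tends to zero. The magnetic response is a further obstacle, since it is very weak at optical frequencies \cite{CCKS}.

A second approach cancels the multipoles of the scattered field by means of concentric layers \cite{AE}. Ammari, Kang, Lee and Lim \cite{AKLL1,AKLL2} combined it with transformation optics. Together with Yu \cite{AKLLY}, they treated the full Maxwell equations. They showed that a coated perfect conductor whose first scattering coefficients vanish at low frequency, called an S-vanishing structure, improves the order of a regularized cloak. Their structures were found numerically. Existence theorems have since been proved for the conductivity equation \cite{SD,DLT}. In this approach the number of cancelled multipoles is fixed. The layered structure must therefore be small compared with the wavelength, and an object of given size is hidden only after a nearly singular change of variables.

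This leaves a basic question. Can a fixed supply of ordinary materials make an arbitrarily large object arbitrarily hard to see? By ordinary we mean isotropic and lossless, with $\mu=1$ and $\ep\ge1$. Dielectric cloaks have been sought by numerical optimization \cite{AS}. There are also lower bounds on the visibility, for a fixed material and design region \cite{JGCS} and over a band of frequencies \cite{HZJJ,CM}. To our knowledge the question has remained open, even for one frequency.

The purpose of this paper is to answer it affirmatively, for any finite set of frequencies at once. Two dielectrics and the vacuum suffice, the cloak may occupy as small a fraction of the radius as we wish, and no change of variables is used. The scattering amplitude is exponentially small in the radius (Theorem \ref{thm:main} and Corollary \ref{cor:cloak}). Thus, with the same materials, larger cloaks can be made less visible. We also show that no radial coating made of these materials does better than exponential order (Proposition \ref{prop:lower}).

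The difficulty is that the number of multipoles to be cancelled is proportional to $R$. Only a bounded thickness is available for each of them, although their spectral parameters are very close, and one scalar profile has to serve both polarizations. We overcome this with three steps. First, a Liouville transformation turns the transverse magnetic equation of a suitable laminate into the transverse electric equation, at a different value of the spectral parameter. Second, we solve the resulting interpolation problem for a single Schr\"odinger operator within the class of reflectionless potentials. These obey a pointwise bound which does not depend on the number of conditions. Physically, we obtain a Bragg mirror with one weak resonance for each multipole. Third, we show that such a mirror amplifies waves of other frequencies very little, so that several mirrors can be stacked.

The tools are classical. We use finite-gap potentials and their trace formulas \cite{Lev,GH}, whose role as a source of uniform bounds is familiar from the work of Marchenko \cite{Mar}, and the finite propagation speed argument of \cite{CGT}. The closest earlier result on prescribing phase shifts at fixed energy is the Newton--Sabatier construction \cite{CS}. It concerns one scalar equation and produces potentials with slowly decaying tails.

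The paper is organized as follows. Section 2 recalls the multipole solutions and scattering coefficients of a layered structure. Section 3 solves the interpolation problem. In Section 4 we construct structures which control a number of multipoles proportional to their radius. Section 5 treats the remaining multipoles and proves the main theorem and its optimality.

\section{Multipole solutions and scattering coefficients}

We normalize the vacuum parameters to one and consider
$$
\nabla\times\bE=ik\bH,\qquad \nabla\times\bH=-ik\ep\bE\quad\text{for }|\Bx|>a,\qquad
\hat\Bx\times\bE=0\quad\text{for }|\Bx|=a .
$$
Here $\ep$ is a positive function of $r=|\Bx|$, equal to $1$ for $r>R$. The perfectly conducting (PEC) sphere $r=a$ isolates any target placed inside it, as in \cite{AKLLY}. We speak of a \emph{$(K_1,K_2)$-structure} if $\ep$ is piecewise constant, with finitely many layers, and takes only the values $1$, $K_1$ and $K_2$.

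Let $\mathbf V_{n,m}$ be the vector spherical harmonics, and put $L=L_n=n(n+1)$ for $n\ge1$. The transverse electric (TE) solutions have $\bE=r^{-1}u(r)\mathbf V_{n,m}$, and the transverse magnetic (TM) solutions have $\bH=r^{-1}v(r)\mathbf V_{n,m}$. The vectors $X=(u,u')$ and $X=(v,v'/\ep)$ are continuous across the interfaces and satisfy
\begin{equation}\label{sys}
\text{TE: }\ X'=\begin{bmatrix}0&1\\ L/r^2-k^2\ep_t&0\end{bmatrix}X,\qquad
\text{TM: }\ X'=\begin{bmatrix}0&\ep_t\\ L\eta/r^2-k^2&0\end{bmatrix}X,
\end{equation}
with $\ep_t=\ep$ and $\eta=1/\ep$. The PEC condition says that $X(a)$ is parallel to $(0,1)$ in the TE case and to $(1,0)$ in the TM case. We take $X$ real. A \emph{mode} is a choice of $k$, $n$ and a polarization.

We shall also use \eqref{sys} with independent functions $\ep_t$ and $\eta$, and call such a pair an \emph{effective medium}. All transfer matrices $\sM$ of \eqref{sys} have determinant one, so $\|\sM^{-1}\|=\|\sM\|$. We measure the distance between directions by
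$$
\angle(X,Z)=\frac{|\det(X,Z)|}{|X||Z|},\qquad\text{so that}\qquad
\angle(\sM X,\sM Z)\le\|\sM\|^2\angle(X,Z).
$$

\begin{lemma}\label{lem:laminate}
Let $K_1>1$, and let $\ep_t,\eta$ be measurable functions on a bounded interval of positive radii, bounded away from $0$, with $K_1\le\ep_t\le K_2/2$ and $1/K_1\le\eta\le1/4$. For any finite set of modes, the transfer matrices of $(\ep_t,\eta)$ can be approximated arbitrarily well by those of finitely many layers with permittivities $1$, $K_1$ and $K_2$.
\end{lemma}

\begin{proof}
For each $\phi_0\in[0,1/4]$ there are $\phi_1,\phi_2\ge0$ with $\phi_0+\phi_1+\phi_2=1$ and $\phi_0+\phi_1K_1+\phi_2K_2=\ep_t$. The quantity $\phi_0+\phi_1/K_1+\phi_2/K_2$ is at most $1/K_1$ for $\phi_0=0$ and at least $1/4$ for $\phi_0=1/4$. So it equals $\eta$ for some $\phi_0$. The resulting fractions are affine functions of $(\ep_t,\eta)$, and hence measurable.

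Divide the interval into short pieces, and fill each piece with three layers of thicknesses $\int\phi_i\,dr$. As the pieces shrink, $\ep\rightharpoonup\ep_t$ and $1/\ep\rightharpoonup\eta$ weakly-$*$. The systems \eqref{sys} are affine in $(\ep_t,\eta)$, so their solutions converge uniformly.
\end{proof}

Let $J_n(t)=tj_n(t)$, $Y_n(t)=ty_n(t)$ and $\Xi_n=J_n+iY_n=th_n^{(1)}$. These functions satisfy $F_n'=F_{n-1}-nF_n/t$, and
\begin{equation}\label{bessel}
|J_n(t)|\le t\min\Big\{1,\frac{t^n}{(2n+1)!!}\Big\},\qquad
1\le|\Xi_{n-1}(t)|\le|\Xi_n(t)|\le\frac{(2n-1)!!}{t^n}\,e^t .
\end{equation}
The bounds for $\Xi_n$ follow from the finite sums for $h_n^{(1)}$ and $|h_n^{(1)}|^2$; see \cite[Chapter 10]{NIST}. Write $\bJ(r)=(J_n(kr),kJ_n'(kr))$, and define $\bY$ and $\bXi$ in the same way. Then $\det(\bJ,\bY)=k$.

Outside the structure, $X$ is a multiple of
$$
Z_\delta=\cos\delta\,\bJ-\sin\delta\,\bY=e^{-i\delta}(\bJ+w\bXi),\qquad w=\frac{e^{2i\delta}-1}{2},
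$$
for a real phase shift $\delta$. We write $w=w_n^{TE}(k)$ or $w=w_n^{TM}(k)$. The scattering coefficients of \cite{AKLLY} are $W_n=-in(n+1)w_n/k$.

For an incident plane wave of unit amplitude, the scattered field behaves like $e^{ikr}(kr)^{-1}\mathbf A_\infty$. The Mie series \cite[Chapter 4]{BH} gives
\begin{equation}\label{amp}
|\mathbf A_\infty|\le\sum_{n\ge1}(2n+1)\big(|w_n^{TE}|+|w_n^{TM}|\big)
\end{equation}
for all directions and polarizations. The total scattering cross section is $2\pi k^{-2}\sum(2n+1)(|w_n^{TE}|^2+|w_n^{TM}|^2)$.

\begin{lemma}\label{lem:phase}
Let $\hat\delta\in\RR$, $\hat w=(e^{2i\hat\delta}-1)/2$ and $Z=Z_{\hat\delta}$. At any radius outside the structure,
\begin{equation}\label{wformula}
|w-\hat w|=\frac{|\det(X,Z)|}{|\det(X,\bXi)|}.
\end{equation}
If $\angle(X,Z)\le\vartheta$ and $4\vartheta|Z||\bXi|\le k$, then $|w-\hat w|\le2\vartheta|Z|^2/k$.
\end{lemma}

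\begin{proof}
We have $|w-\hat w|=|\sin(\delta-\hat\delta)|$, $\det(Z_\delta,Z)=k\sin(\delta-\hat\delta)$ and $|\det(Z_\delta,\bXi)|=k$. This gives \eqref{wformula}. If $|X|=1$, then $X$ is within $2\vartheta$ of $\pm Z/|Z|$. So the denominator is at least $k/|Z|-2\vartheta|\bXi|\ge k/(2|Z|)$, and the numerator is at most $\vartheta|Z|$.
\end{proof}

\section{An interpolation problem for Schr\"odinger operators}

In this section $c$ and $C$ are positive absolute constants. Let $V$ be a bounded real function on $(0,\infty)$. Its Weyl function is $\fm(\lambda)=\psi'(0)/\psi(0)$, where $\psi$ is the square integrable solution of $-\psi''+V\psi=\lambda\psi$. Let $\mathcal H$ be the operator $-d^2/dx^2+V$ with the Dirichlet condition at $0$. Its spectrum is the complement of the largest open subset of $\RR$ across which $\fm$ continues analytically with real values. For real $\lambda$ outside the spectrum and $\psi(0)=1$, we have $\|\psi\|_{L^2}^2=\fm'(\lambda)$.

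We use the following classical description of finite-gap potentials; see \cite[Chapter 8]{Lev} and \cite[Chapter 1]{GH}. It corresponds to placing all the Dirichlet eigenvalues on the right half-line.

\begin{theorem}\label{thm:finitegap}
Let $E_0<E_1<\dots<E_{2g}$, and let $\nu_j\in[E_{2j-1},E_{2j}]$ for $j=1,\dots,g$. Put
$$
H(\lambda)=2i\,\frac{\sqrt{\prod_{l=0}^{2g}(\lambda-E_l)}}{\prod_{j=1}^g(\lambda-\nu_j)},\qquad
\rho_j=\lim_{\lambda\to\nu_j}(\nu_j-\lambda)H(\lambda),
$$
with the branch for which $H$ maps the upper half-plane into itself. There is a smooth bounded real potential $V$ on $\RR$ whose Weyl function on $(0,\infty)$ is
\begin{equation}\label{weyl}
\fm(\lambda)=\frac12H(\lambda)+\frac12\sum_j\frac{\rho_j}{\nu_j-\lambda}.
\end{equation}
Moreover, for every $x$ there are points $\nu_j(x)\in[E_{2j-1},E_{2j}]$ such that
\begin{align*}
V(x)&=E_0+\sum_j\big(E_{2j-1}+E_{2j}-2\nu_j(x)\big),\\
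V(x)^2-\tfrac12V''(x)&=E_0^2+\sum_j\big(E_{2j-1}^2+E_{2j}^2-2\nu_j(x)^2\big).
\end{align*}
\end{theorem}

Fix $0<\gamma\le1/4$. Let $H_0$ be the function $H$ for $g=1$, $(E_0,E_1,E_2)=(-1,-\gamma,\gamma)$ and $\nu_1=-\gamma$. Thus
$$
H_0(\lambda)=-2\sqrt{\frac{(1+\lambda)(\gamma-\lambda)}{\gamma+\lambda}}\qquad\text{for }|\lambda|<\gamma .
$$

\begin{lemma}\label{lem:soliton}
Let $[\nu_j-d_j,\nu_j]$ be finitely many disjoint intervals of positive length in $(-\gamma,\gamma)$. Put
\begin{equation}\label{H}
H(\lambda)=H_0(\lambda)\prod_j\Big(1+\frac{d_j}{\lambda-\nu_j}\Big),
\end{equation}
and define $\rho_j$ as above. Then \eqref{weyl} is the Weyl function of a potential $V=q-1$, where $q\in C^{1,1}[0,\infty)$ and
\begin{equation}\label{qbound}
|q|\le2\gamma,\qquad |q''+4q|\le16\gamma^2 .
\end{equation}
The spectrum of $\mathcal H$ is contained in $[-1,-\gamma]\cup[\gamma,\infty)\cup\{\nu_j\}_j$.
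\end{lemma}

\begin{proof}
For small $h>0$, apply Theorem \ref{thm:finitegap} with the bands $[-1,-\gamma]$, $[\nu_j-d_j-h,\nu_j-d_j]$ and $[\gamma,\infty)$. Take the point $-\gamma$ in the first gap and the points $\nu_j$ in the others.

The gaps lie in $[-\gamma,\gamma]$. So the sum in the first trace formula is at most $2\gamma$ in absolute value, and the sum in the second is at most $4\gamma^2$. For $q=V+1$ this reads $|q|\le2\gamma$ and $|q^2-2q-q''/2|\le4\gamma^2$, which gives \eqref{qbound}.

Now let $h\to0$. A subsequence of the potentials converges locally uniformly, and \eqref{qbound} is preserved. The potentials are uniformly bounded, so the Weyl functions converge for nonreal $\lambda$. Their limit is \eqref{weyl}, with $H$ given by \eqref{H}. The assertion about the spectrum can be read off from this formula.
\end{proof}

The next proposition is the main tool. The bounds \eqref{qbound} in it do not depend on the number of conditions or on their separation.

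\begin{prop}\label{prop:interp}
Let $z_1,\dots,z_Q\in[-\gamma/2,\gamma/2]$ have mutual distances at least $\varrho$, where $0<\varrho\le\gamma$, and put
$$
\Pi=\min_j\prod_{i\ne j}|z_i-z_j| .
$$
Let $S\ge1$ and $y_1,\dots,y_Q\in[-S,S]$. Then there is $q$ satisfying \eqref{qbound} such that, for each $j$, the solution of
$$
-\psi''+(q-1)\psi=z_j\psi,\qquad\psi(0)=1,\quad\psi'(0)=y_j
$$
satisfies
\begin{equation}\label{decay}
|\psi(x)|+|\psi'(x)|\le\frac{C^Q}{\Pi}\Big(\frac{QS}{\varrho}\Big)^2e^{-c\gamma x}\qquad\text{for all }x\ge CQ/\gamma .
\end{equation}
\end{prop}

\begin{proof}
\emph{Interpolation.} Put $d=\varrho/(100Q)$ and $s=d/(4S)$. For $t\in[-d,d]^Q$, let $d_j=|t_j|$, and let $\nu_j=z_j+s$ if $t_j\ge0$ and $\nu_j=z_j-s$ if $t_j<0$. Define $\fm$ by \eqref{weyl} and \eqref{H}. Indices with $d_j=0$ do not contribute. Let
$$
F_j(\lambda)=-H_0(\lambda)\prod_{i\ne j}\Big(1+\frac{d_i}{\lambda-\nu_i}\Big).
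$$
For real $\lambda$ with $|\lambda-z_j|\le s$ we have $1\le F_j(\lambda)\le4$. Also $\rho_j=F_j(\nu_j)d_j$. Therefore
$$
\fm(z_j)=-\frac{F_j(z_j)}{2}+\frac{F_j(z_j)+F_j(\nu_j)}{2}\,\frac{t_j}{s}+\frac12\sum_{i\ne j}\frac{\rho_i}{\nu_i-z_j}.
$$
This is a continuous function of $t$. The first and third terms together are at most $3$ in absolute value. The second is at least $4S$ for $t_j=d$, and at most $-4S$ for $t_j=-d$. By the Poincar\'e--Miranda theorem, there is $t$ with $\fm(z_j)=y_j$ for all $j$.

Let $q$ be given by Lemma \ref{lem:soliton} for this $t$. Fix $j$ and write $z=z_j$. The solution $\psi$ in the statement is then the square integrable one. On the disc $|\lambda-z|\le s/2$, the function $\fm$ is analytic and $|\fm|\le CS$. By Cauchy's estimate,
\begin{equation}\label{psinorm}
\|\psi\|_{L^2}^2=\fm'(z)\le CS/s .
\end{equation}

\emph{A spectral multiplier.} Put $\xi=\sqrt{\lambda+2}$, $\xi_0=\sqrt{z+2}$ and
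$$
g(\xi)=\operatorname{sinc}\frac{b(\xi-\xi_0)}{\gamma}+\operatorname{sinc}\frac{b(\xi+\xi_0)}{\gamma},\qquad\operatorname{sinc}\tau=\frac{\sin\tau}{\tau},
$$
where $b\ge1$. This is an even entire function of exponential type $b/\gamma$, and $g(\xi_0)\ge1/2$. On the bands $[-1,-\gamma]\cup[\gamma,\infty)$ we have $|\lambda|\ge\gamma$ and $|\lambda-z|\ge|\lambda|/2$. Hence
$$
|g(\xi)|\le\frac{2\gamma(\xi+\xi_0)}{b|\lambda-z|}\le\frac Cb(1+|\lambda|)^{-1/2}.
$$
We fix the absolute constant $b$ so that $|g(\xi)/g(\xi_0)|\le e^{-1}(1+|\lambda|)^{-1/2}$ on the bands. For an integer $M\ge2Q$, define
$$
G(\lambda)=\Big(\frac{g(\xi)}{g(\xi_0)}\Big)^M\prod_{i=1}^Q\frac{\lambda-\nu_i}{z-\nu_i}.
$$
Then $G(z)=1$, and $G$ vanishes at all the points $\nu_i$. We have $|\lambda-\nu_i|\le1+|\lambda|$, $|z-\nu_j|=s$, and $|z-\nu_i|\ge|z-z_i|/2$ for $i\ne j$. Consequently
\begin{equation}\label{Gnorm}
\|G(\mathcal H)\|\le\frac{2^Q}{s\Pi}\,e^{-M}.
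\end{equation}

\emph{Decay.} Let $\chi$ be smooth, with $0\le\chi\le1$, $\chi=0$ near $0$ and $\chi=1$ on $[1,\infty)$. Then $\chi\psi$ is in the domain of $\mathcal H$, and $f=(\mathcal H-z)(\chi\psi)$ is supported in $[0,1]$. We have
$$
\chi\psi-G(\mathcal H)(\chi\psi)=\Phi(\mathcal H)f,\qquad \Phi(\lambda)=\frac{1-G(\lambda)}{\lambda-z}.
$$
As a function of $\xi$, $\Phi$ is even, entire, integrable on $\RR$ and of exponential type at most $Mb/\gamma$. So $\Phi(\mathcal H)$ is a superposition of the operators $\cos(\tau\sqrt{\mathcal H+2})$ with $|\tau|\le Mb/\gamma$. By finite propagation speed, $\Phi(\mathcal H)f$ is supported in $[0,1+Mb/\gamma]$. Beyond this interval, $\psi=G(\mathcal H)(\chi\psi)$.

Given $x\ge CQ/\gamma$, take $M=\lfloor\gamma(x-2)/b\rfloor$. Then \eqref{psinorm} and \eqref{Gnorm} bound the $L^2$ norm of $\psi$ on $[x-1,x+1]$ by the right-hand side of \eqref{decay}. The differential equation turns this into the pointwise bound.
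\end{proof}

\section{S-vanishing structures of large order}

We fix $0<\theta<1$ and distinct positive wave numbers $k_1,\dots,k_P$. From now on, $c$ and $C$ depend only on these data. We also fix an irrational number $\kappa\ge32\theta^{-4}$ whose square is an integer.

The construction involves parameters $\sigma\ge\max_pk_p$, $0<\gamma\le1/4$ and $K$. We always assume that $K$ is large in terms of $\sigma$ and $\gamma$, and that $R$ is large in terms of all three. The symbol $C_K$ denotes constants which may depend on $\sigma,\gamma,K$, but not on $R$. We put $N=\lceil\sigma R\rceil$. The \emph{controlled modes} are the $2PN$ modes with $k\in\{k_1,\dots,k_P\}$ and $n\le N$.

\subsection{Reduction to one polarization}

The TE system does not involve $\eta$. We use this freedom to make the TM system equivalent to it.

\begin{lemma}\label{lem:TM}
Let $k\in\{k_1,\dots,k_P\}$, and let $\ep_t$ be measurable on $[b',\infty)$, with $b'\ge\theta R$ and
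\begin{equation}\label{eprange}
K/2\le\ep_t\le2K/\theta^2 .
\end{equation}
There are functions $f(r)$ and $\eta(r)$ and matrices $\sC(r)$ such that
\begin{equation}\label{etarange}
0<f(r)-r\le\frac{C}{\sqrt K},\qquad \frac2K\le\eta\le\frac CK,\qquad\|\sC^{\pm1}\|\le C_K,
\end{equation}
and the following holds for every $L$. If $\hat X$ solves the TE system with $\kappa L$ in place of $L$, then $X(r)=\sC(r)\hat X(f(r))$ solves the TM system. Both $f(r)$ and $\sC(r)$ depend only on the values of $\ep_t$ on $[r,\infty)$.
\end{lemma}

\begin{proof}
Let $y_r$ and $\tilde y_r$ solve $y''+k^2\ep_ty=0$, with Cauchy data $(1,0)$ and $(0,1)$ at $r$. Let $f=f(r)$ be the first zero of $y_r$ to the right of $r$. Sturm's comparison theorem gives $f-r\le\pi/(k\sqrt{2K})$. Put $A=-y_r'(f)/k>0$. Then
$$
A^2=\int_r^f\ep_t\,(-2y_ry_r')\,ds ,
$$
and the weight $-2y_ry_r'$ is nonnegative with integral one. So $A^2$ also lies in the range \eqref{eprange}.

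The Wronskian gives $\tilde y_r(f)=1/(kA)$. Moreover, $y_r(s)$ is locally Lipschitz in $r$, with $\partial_ry_r=k^2\ep_t(r)\tilde y_r$. By the implicit function theorem, $f$ is locally Lipschitz and $f'=\ep_t/A^2$ almost everywhere.

Let $\Phi$ be a fundamental matrix of the TE system with $L=0$. The constant matrix $\mathsf B:(u,u')\mapsto(u'/k,-ku)$ maps solutions of that system to solutions of the TM system with $L=0$. Define
$$
\sC(r)=\mathsf B\,\Phi(r)\Phi(f(r))^{-1}=\begin{bmatrix}A&0\\-k\tilde y_r'(f)&1/A\end{bmatrix}.
$$
Its entries are bounded by $C_K$, and its determinant is one. Let $e_2=(0,1)$. Since $(\Phi^{-1}\hat X)'(s)=\kappa Ls^{-2}\hat X_1\Phi^{-1}e_2$, the vector $X=\sC\,\hat X(f)$ satisfies
$$
X'=\begin{bmatrix}0&\ep_t\\-k^2&0\end{bmatrix}X+\frac{\kappa Lf'}{f^2}\hat X_1(f)\,\sC e_2
=\begin{bmatrix}0&\ep_t\\-k^2&0\end{bmatrix}X+\frac{\kappa L\ep_t}{A^4f^2}X_1e_2 .
$$
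This is the TM system with $\eta=\kappa r^2\ep_t/(A^4f^2)$. For large $R$ we have $1/2\le r^2/f^2\le1$. Hence $\kappa\theta^4/(16K)\le\eta\le8\kappa/(\theta^2K)$, which completes \eqref{etarange}.
\end{proof}

\subsection{A shell for one frequency}

Put $\ell=P^{-1}\log(1/\theta)$.

\begin{prop}\label{prop:shell}
Let $\gamma\le c$, let $[b',b]\subset[\theta R,R]$ satisfy $\ell/2\le\log(b/b')\le\ell$, and let $k\in\{k_1,\dots,k_P\}$. Let $0<\vartheta<1$, and assign a unit vector $Z$ to each of the $2N$ controlled modes with wave number $k$. There is an effective medium on $[b',b]$, satisfying \eqref{eprange} and $2/K\le\eta\le C/K$, whose transfer matrices $\sM$ from $b'$ to $b$ have the following properties.
\begin{itemize}
\item[(i)] For each controlled mode with wave number $k$, there is a unit vector $\tilde Z$ with $\angle(\tilde Z,Z)\le\vartheta$ and
$$
|\sM^{-1}\tilde Z|\le(CK)^{2N}\vartheta^{-2}\exp\big(-c\gamma\sqrt K R\big).
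$$
\item[(ii)] For each controlled mode with wave number $k'\ne k$,
$$
\|\sM\|\le C_K\exp\big(C(\gamma^2+\sigma^2/K)\sqrt KR\big).
$$
\end{itemize}
\end{prop}

\begin{proof}
Put $\Lambda=Kk^2R^2$ and $x=\sqrt\Lambda\log(b/r)$. The shell corresponds to $0\le x\le T$, where $c\sqrt KR\le T\le C\sqrt KR$. For a function $q$ satisfying \eqref{qbound}, to be chosen below, define
\begin{equation}\label{ept}
k^2r^2\ep_t(r)=\Lambda\big(1-q(x)\big)+\tfrac14\qquad\text{for }b'\le r\le b .
\end{equation}
Then \eqref{eprange} holds. For the purpose of applying Lemma \ref{lem:TM}, extend $\ep_t$ by the constant $K$ for $r>b$. Let $f$, $\eta$ and $\sC$ be given by that lemma. Note that $f(b)$ and $\sC(b)$ do not depend on $q$.

\emph{Proof of} (i). With $u=\sqrt r\,\psi(x)$, the TE system in the shell becomes
\begin{equation}\label{schr}
-\psi''+(q-1)\psi=-\frac L\Lambda\,\psi .
\end{equation}
By Lemma \ref{lem:TM}, the TM system corresponds to the same equation with $\kappa L$ in place of $L$. We thus have $Q=2N$ spectral points, namely $-L_n/\Lambda$ and $-\kappa L_n/\Lambda$ for $1\le n\le N$. They lie in $[-\gamma/2,0]$ when $K$ is large.

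We first estimate their separation. Since $\kappa$ is irrational and $\kappa^2$ is an integer,
$$
|L_n-\kappa L_{n'}|=\frac{|L_n^2-\kappa^2L_{n'}^2|}{L_n+\kappa L_{n'}}\ge\frac1{2\kappa L_N}.
$$
So we may take $\varrho=1/(2\kappa L_N\Lambda)$. Next write the points as $z_i=-\zeta_i^2/\Lambda$ with $\zeta_i>0$. The $\zeta_i$ form a union of two $1$-separated sets. For fixed $j$, the $m$-th smallest of the distances $|\zeta_i-\zeta_j|$, $i\ne j$, is therefore at least $(m-2)/4$. We use $|z_i-z_j|\ge\varrho$ for the five nearest points, and $|z_i-z_j|\ge|\zeta_i-\zeta_j|^2/\Lambda$ for the others. Since $Q\ge2kR$, Stirling's formula gives, for large $R$,
$$
\Pi\ge\varrho^5\prod_{m=6}^{Q-1}\frac{(m-2)^2}{16\Lambda}\ge\Big(\frac cK\Big)^Q .
$$

For each mode, the vector $X(b)$ determines the Cauchy data of $\psi$ at $x=0$ through a linear isomorphism. In the TM case we apply $\sC(b)^{-1}$ and then solve the TE system from $f(b)$ back to $b$, where $\ep_t=K$. These isomorphisms do not depend on $q$, and their condition numbers are at most $C_K$. We can therefore choose $\tilde Z$ with $\angle(\tilde Z,Z)\le\vartheta$ whose image is parallel to $(1,y)$, with $|y|\le S=C_K/\vartheta$.

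Let $q$ be given by Proposition \ref{prop:interp} for these slopes $y$. The vector $\sM^{-1}\tilde Z$ is determined by the Cauchy data of $\psi$ at the radius $b'$ in the TE case, and at the radius $f(b')$ in the TM case. Both radii correspond to values $x\ge T/2$, and $T/2\ge CQ/\gamma$ for large $K$. So \eqref{decay} applies and gives (i). The constants $C_K$ and the fixed powers of $R$ are absorbed into $(CK)^{2N}$.

\emph{Proof of} (ii). Let $\omega=(k'/k)^2\ne1$. Put $(u,p)=X$ in the TE case and $(u,p)=(X_2,-k'^2X_1)$ in the TM case. In the latter case,
$$
u'=\Big(1-\frac{L\eta}{k'^2r^2}\Big)p,\qquad p'=-k'^2\ep_tu .
$$
Set $\psi=u/\sqrt r$ and $\varphi=-p\sqrt{r/\Lambda}$. Both $L/\Lambda$ and $L\eta/r^2$ are at most $C\sigma^2/K$. By \eqref{ept}, in both cases,
$$
\frac{d\psi}{dx}=\varphi+g_1,\qquad\frac{d\varphi}{dx}=-\omega(1-q)\psi+g_2,\qquad
|g_1|+|g_2|\le\frac{C\sigma^2}K(|\psi|+|\varphi|).
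$$
Let $\alpha=\omega/(2\omega-2)$, and consider the modified energy
$$
\mathcal E=(1+\alpha q)\varphi^2-\alpha q'\psi\varphi+\omega(1-\alpha q)\psi^2 .
$$
By \eqref{qbound} and interpolation, $|q'|\le C\gamma$. So $\mathcal E$ is comparable to $\psi^2+\varphi^2$ when $\gamma\le c$. Apart from the terms containing $g_1$ and $g_2$, a direct computation gives
$$
\frac{d\mathcal E}{dx}=\big(2\omega\alpha q^2-\alpha(q''+4q)\big)\psi\varphi-\omega\alpha qq'\psi^2 .
$$
Using \eqref{qbound} again, we obtain $|d\mathcal E/dx|\le C(\gamma^2+\sigma^2/K)\mathcal E$. Now (ii) follows from Gronwall's inequality.
\end{proof}

\subsection{Stacking the shells}

The gain in (i) is linear in $\gamma$, whereas the loss in (ii) is quadratic. This allows us to use one shell for each frequency.

\begin{prop}\label{prop:stack}
Given $\sigma\ge\max_pk_p$ and $\beta_1>0$, there is $K_*$ with the following property. Let $K_1\ge K_*$ and $K_2\ge8K_1/\theta^2$, and let $R$ be large. Assign a nonzero real vector $Z$ to each controlled mode. Then there is a $(K_1,K_2)$-structure, with core radius $a\in[\theta R,\theta R+1]$ and layers in $[a,R-1]$, such that
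$$
\angle\big(X(R-1),Z\big)\le e^{-\beta_1R}\qquad\text{for every controlled mode.}
$$
\end{prop}

\begin{proof}
Put $K=2K_1$. Let $R-1=b_1>\dots>b_{P+1}=\theta R+1$ be a geometric progression. For large $R$, each shell $[b_{p+1},b_p]$ satisfies the hypothesis of Proposition \ref{prop:shell}. With the constant $c$ from part (i) of that proposition, set
$$
B=\exp\big(c\gamma\sqrt KR/20\big).
$$
We choose first $\gamma$ small, then $K_*$ large, and then $R$ large. We can arrange that the $P$-th power of the bound in (ii) is at most $B$, that $(CK)^{2N}\le B$, and that $B\ge3e^{\beta_1R}$.

\emph{The shells.} We construct them from the outside in. Suppose that the first $p-1$ shells are known. For each mode with wave number $k_p$, transport $Z$ from $b_1$ to $b_p$ through these shells. Apply Proposition \ref{prop:shell} to the resulting directions, with $k=k_p$ and $\vartheta=B^{-3}$. The bound in (i) is then at most $B^{-13}$.

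For a controlled mode, let $\sM$ now denote the transfer matrix from $b_{P+1}$ to $b_1$. By (ii), the shells outside its own shell have a transfer matrix of norm at most $B$, and so do the shells inside. Transporting $\tilde Z$ back to $b_1$, we obtain a unit vector $Z'$ with
\begin{equation}\label{Zprime}
\angle(Z',Z)\le B^{-1},\qquad|\sM^{-1}Z'|\le B^{-11}.
\end{equation}

\emph{The core.} We fill $[a,b_{P+1}]$ with the material $K_1$, and choose $a$ so as to avoid resonances. For each controlled mode, take a unit vector $Z''$ with $|\sM^{-1}Z''|\ge1$. Let $U(r)$, for $\theta R\le r\le b_{P+1}$, be the solution in the material $K_1$ with $U(b_{P+1})=\sM^{-1}Z''/|\sM^{-1}Z''|$.

Normalize $X(a)$ to be $(0,1)$ or $(1,0)$. The constant $|\det(X,U)|$ then equals $|U_1(a)|$ in the TE case and $|U_2(a)|$ in the TM case. On this layer the coefficients of \eqref{sys} are bounded by $C_K$, so $|U|$ and $|X|$ lie between $1/C_K$ and $C_K$. Furthermore, $U_1'=U_2$ in the TE case. In the TM case, $U_2'=(L/(K_1r^2)-k^2)U_1$, and the coefficient is less than $-k^2/2$.

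Thus the relevant component of $U$ has a bounded derivative, and near each point where the component is small, its derivative stays bounded away from zero. It follows that the set of $a\in[\theta R,\theta R+1]$ for which $|\det(X,U)|\le R^{-2}$ has measure at most $C_KR^{-2}$. There are only $2PN$ controlled modes, so we can choose $a$ outside all these sets.

Write $X_0=X(b_{P+1})$. Then
$$
|\sM X_0|\ge|\det(\sM X_0,Z'')|=|\det(X_0,\sM^{-1}Z'')|\ge R^{-2},
$$
and, by \eqref{Zprime},
$$
\angle(\sM X_0,Z')=\frac{|\det(X_0,\sM^{-1}Z')|}{|\sM X_0|}\le C_KR^2B^{-11}\le B^{-1}.
$$
Hence $\angle(X(b_1),Z)\le2B^{-1}$ for the effective medium.

\emph{The layers.} By \eqref{eprange} and \eqref{etarange}, we have $K_1\le\ep_t\le K_2/2$ and $1/K_1\le\eta\le1/4$ in the shells. Lemma \ref{lem:laminate} allows us to replace the effective medium by finitely many isotropic layers, while changing the $2PN$ directions by less than $B^{-1}$.
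\end{proof}

\section{Near cloaking with fixed materials}

It remains to deal with the modes of order $n>N$. They are evanescent outside the structure, but they propagate in the dielectrics and could be resonant. We detune all of them with one very thin layer. This gives the main result of the paper.

\begin{theorem}\label{thm:main}
Let $0<\theta<1$, $\beta>0$ and $\sigma_0\ge0$, and let $k_1,\dots,k_P$ be distinct positive wave numbers. There is $K_*>1$ such that, for any $K_1\ge K_*$ and $K_2\ge8K_1/\theta^2$, there is $R_0$ with the following property.

Let $R\ge R_0$. For $n\le\sigma_0R$ and $1\le p\le P$, let $\hat w_n^{TE}(k_p)$ and $\hat w_n^{TM}(k_p)$ be arbitrary numbers of the form $(e^{2i\hat\delta}-1)/2$, with $\hat\delta$ real. Set them equal to zero for $n>\sigma_0R$. Then there is a $(K_1,K_2)$-structure in the ball of radius $R$, with a PEC core of radius $a\in[\theta R,\theta R+1]$, such that
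$$
\sum_{n\ge1}(2n+1)\Big(\big|w_n^{TE}(k_p)-\hat w_n^{TE}(k_p)\big|+\big|w_n^{TM}(k_p)-\hat w_n^{TM}(k_p)\big|\Big)\le e^{-\beta R}
$$
for $p=1,\dots,P$.
\end{theorem}

\begin{proof}
\emph{Choice of the constants.} For each mode let $Z(r)=Z_{\hat\delta}(r)$, where $\hat\delta=0$ if $n>\sigma_0R$. There is $C_0$, depending only on $\sigma_0$ and the wave numbers, such that for any fixed $\sigma$ and all large $R$,
\begin{equation}\label{C0}
|Z|^2+|Z||\bXi|\le e^{C_0R}\qquad\text{for }R-1\le r\le R,\quad n\le\lceil\sigma R\rceil .
\end{equation}
For $n\le\sigma_0R$ this follows from the upper bound for $\Xi_n$ in \eqref{bessel}. For larger $n$ we have $Z=\bJ$. Then \eqref{bessel} gives $|J_n|+|J_{n-1}|\le2t$ and $(|J_n|+|J_{n-1}|)|\Xi_n|\le(1+t)e^t$, with $t=kr$. The derivatives are bounded by means of the recurrence relation.

Put $\beta_1=\beta+C_0+1$ and $\sigma=\max\{\sigma_0,\ e^5\max_pk_p,\ \beta+\beta_1\}$. Apply Proposition \ref{prop:stack} to the vectors $Z(R-1)$. On top of the resulting structure, add a layer $[R-1,b]$ of the material $K_1$, where
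$$
b\in I=[R-1,\ R-1+e^{-\beta_1R}]
$$
is still to be chosen.

\emph{The modes with $n\le N$.} The coefficients of \eqref{sys} in the new layer and in the vacuum are bounded by $C_K$ on $I$. So $\angle(X(b),Z(b))\le C_Ke^{-\beta_1R}$ for every $b\in I$. By Lemma \ref{lem:phase} and \eqref{C0}, we have $|w-\hat w|\le C_Ke^{-(\beta+1)R}$. For large $R$, these modes contribute at most $e^{-\beta R}/2$ to the sum.

\emph{The modes with $n>N$.} Here $t=kr\le e^{-5}n$ on $I$. Since $(2n-1)!!\ge(n/e)^n$, it follows from \eqref{bessel} and the recurrence relation that
$$
|\bJ|\le Cne^{-4n},\qquad|Y_n|\ge\tfrac12|\Xi_n|\ge\tfrac12,\qquad|y|\le n,\quad\text{where }y(r)=\frac{kY_n'(kr)}{Y_n(kr)}.
$$
Continue $X$ through the material $K_1$ on all of $I$, and put $D=X_2/X_1-y$. Subtracting the Riccati equations for $X_2/X_1$ and for $y$, we find
\begin{align*}
\text{TE:}\quad D'&=-k^2(K_1-1)-D(2y+D),\\
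\text{TM:}\quad D'&=-(1-1/K_1)L/r^2-(K_1-1)y^2-K_1D(2y+D).
\end{align*}
Let $\tau_n=e^{-\beta_1R-n}$. For large $R$, both equations give $D'\le-c$ wherever $|D|\le\tau_n$.

Thus $D$ crosses the strip $|D|\le\tau_n$ only downwards, and two crossings must be separated by a zero of $X_1$. On $I$, the function $X_1$ solves $X_1''+(k^2K_1-L/r^2)X_1=0$. By Sturm's theorem it has at most one zero on this short interval. The set $\{r\in I:|D(r)|\le\tau_n\}$ therefore has measure at most $C\tau_n$.

The sum of these measures, over $n>N$, the two polarizations and the $P$ wave numbers, is less than the length of $I$. We choose $b$ outside all these sets. At $r=b$, formula \eqref{wformula} with $X=(1,y+D)$ gives
$$
|w|\le\frac{|\det(X,\bJ)|}{|\det(X,\bY)|}\le C\,\frac{(1+|y|+|D|)\,|\bJ|}{|Y_n|\,|D|}\le Cn^2e^{\beta_1R-3n}.
$$
The same bound holds if $X_1(b)=0$. These modes contribute at most $e^{\beta_1R-2N}\le e^{-\beta R}/2$ to the sum, which completes the proof.
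\end{proof}

Taking all the numbers $\hat w$ equal to zero and using \eqref{amp}, we obtain the cloak.

\begin{cor}\label{cor:cloak}
Given $0<\theta<1$, $\beta>0$ and $k_1,\dots,k_P$, there are fixed permittivities $1<K_1<K_2$ with the following property. For every large $R$, there is a $(K_1,K_2)$-structure of outer radius at most $R$ whose PEC core contains the ball of radius $\theta R$, and for which
$$
|\mathbf A_\infty|\le e^{-\beta R}
$$
at each $k_p$, uniformly in the incident direction, the polarization and the direction of observation.

In particular, any bounded target can be hidden at these frequencies, to any accuracy, using a PEC sphere and the same two dielectrics.
\end{cor}

Other choices of $\hat w$ give other devices. For example, take $\hat\delta=\pi/2$ for all $n\le\sigma_0R$. The cross section at $k_p$ is then asymptotic to $4(\sigma_0/k_p)^2\pi R^2$. Thus fixed materials can also make the cross section of a large sphere exceed any given multiple of its geometric cross section.

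We finish by showing that the order in Corollary \ref{cor:cloak} cannot be improved.

\begin{prop}\label{prop:lower}
Let $k>0$, $0<\theta<1$ and $K_2\ge1$. There is $C_1$ such that, for all large $R$, every radial coating with $1\le\ep\le K_2$ in the ball of radius $R$, around a PEC core of radius $a\in[\theta R,R]$, satisfies
$$
|w_n^{TM}(k)|\ge e^{-C_1R}\qquad\text{for }n=\lceil2\sqrt{K_2}\,kR\rceil .
$$
In particular, its total scattering cross section is at least $2\pi k^{-2}e^{-2C_1R}$.
\end{prop}

\begin{proof}
The ratio $z=X_2/X_1$ satisfies $z(a)=0$ and $z'=L/(\ep r^2)-k^2-\ep z^2$. Let $v_0$ solve the vacuum equation with Cauchy data $(1,0)$ at $a$, and put $z_0=v_0'/v_0$. Since $L/(\ep r^2)>k^2$ and $\ep\ge1$, comparison gives $0\le z\le z_0\le\sqrt L/a$ on $[a,R]$. In particular, $v_0(R)\le e^{\sqrt L/\theta}$.

The function $J_n$ is positive and convex on $(0,kR]$. Taking $X(R)=(1,z(R))$ and using the Wronskian of $v_0$ and $J_n(kr)$, we get
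$$
\det(X,\bJ)(R)\ge kJ_n'(kR)-z_0(R)J_n(kR)=\frac{kJ_n'(ka)}{v_0(R)} .
$$
By convexity, $J_n'(ka)\ge J_n(ka)/(ka)$. Also $|\bJ||\bXi|\ge k$, and $|\bXi|\le e^{C_2R}$ on $[a,R]$ by \eqref{bessel}, with $C_2$ independent of $R$. So $\det(X,\bJ)(R)$ is bounded below by an exponential in $-R$, while $|\det(X,\bXi)(R)|$ is bounded above by an exponential in $R$. The assertion follows from \eqref{wformula}.
\end{proof}

\section{Conclusion}

We have shown that concentric layers of two fixed, isotropic, nonmagnetic dielectrics, with vacuum gaps, can hide a perfectly conducting sphere of any large radius at any finite set of frequencies. The remaining visibility is exponentially small in the radius, and this order is optimal among radial coatings made of such materials. The construction controls a number of multipoles proportional to the radius and does not use transformation optics.

The result is an existence theorem. The permittivity $K_*$ produced by the proof is large, and we have not estimated the number of layers required in Lemma \ref{lem:laminate}. We make no claim of invisibility away from the prescribed frequencies. It would be interesting to find the smallest contrast for which the theorem holds, and to know whether a number of layers proportional to $R$ is enough.

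\begin{thebibliography}{99}

\bibitem{AE} A. Al\`u and N. Engheta, Achieving transparency with plasmonic and metamaterial coatings, Phys. Rev. E, 72 (2005), 016623.

\bibitem{AKLL1} H. Ammari, H. Kang, H. Lee, and M. Lim, Enhancement of near cloaking using generalized polarization tensors vanishing structures. Part I: The conductivity problem, Comm. Math. Phys., 317 (2013), 253--266.

\bibitem{AKLL2} H. Ammari, H. Kang, H. Lee, and M. Lim, Enhancement of near-cloaking. Part II: The Helmholtz equation, Comm. Math. Phys., 317 (2013), 485--502.

\bibitem{AKLLY} H. Ammari, H. Kang, H. Lee, M. Lim, and S. Yu, Enhancement of near cloaking for the full Maxwell equations, SIAM J. Appl. Math., 73 (2013), 2055--2076; arXiv:1212.5685.

\bibitem{AS} J. Andkj{\ae}r and O. Sigmund, Topology optimized low-contrast all-dielectric optical cloak, Appl. Phys. Lett., 98 (2011), 021112.

\bibitem{BL} G. Bao and H. Liu, Nearly cloaking the electromagnetic fields, SIAM J. Appl. Math., 74 (2014), 724--742.

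\bibitem{BH} C. F. Bohren and D. R. Huffman, Absorption and Scattering of Light by Small Particles, Wiley, 1983.

\bibitem{CCKS} W. Cai, U. K. Chettiar, A. V. Kildishev, and V. M. Shalaev, Optical cloaking with metamaterials, Nature Photonics, 1 (2007), 224--227.

\bibitem{CM} M. Cassier and G. W. Milton, Bounds on Herglotz functions and fundamental limits of broadband passive quasistatic cloaking, J. Math. Phys., 58 (2017), 071504.

\bibitem{CS} K. Chadan and P. C. Sabatier, Inverse Problems in Quantum Scattering Theory, 2nd ed., Springer, 1989.

\bibitem{CGT} J. Cheeger, M. Gromov, and M. Taylor, Finite propagation speed, kernel estimates for functions of the Laplace operator, and the geometry of complete Riemannian manifolds, J. Differential Geom., 17 (1982), 15--53.

\bibitem{DLT} Y. Deng, H. Liu, and L. Tao, Exact high-order GPT cancellation in noncircular multilayers, arXiv:2609.08924.

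\bibitem{GL} E. Gemida and M. Lim, Cloaking laminate design based on GPT-vanishing structures, arXiv:2601.17932.

\bibitem{GH} F. Gesztesy and H. Holden, Soliton Equations and Their Algebro-Geometric Solutions, Vol. I, Cambridge University Press, 2003.

\bibitem{GKLU} A. Greenleaf, Y. Kurylev, M. Lassas, and G. Uhlmann, Isotropic transformation optics: approximate acoustic and quantum cloaking, New J. Phys., 10 (2008), 115024.

\bibitem{GLU} A. Greenleaf, M. Lassas, and G. Uhlmann, On nonuniqueness for Calder\'on's inverse problem, Math. Res. Lett., 10 (2003), 685--693.

\bibitem{HZJJ} H. Hashemi, B. Zhang, J. D. Joannopoulos, and S. G. Johnson, Delay-bandwidth and delay-loss limitations for cloaking of large objects, Phys. Rev. Lett., 104 (2010), 253903.

\bibitem{JGCS} L. Jelinek, M. Gustafsson, M. Capek, and K. Schab, Fundamental bounds on the performance of monochromatic passive cloaks, arXiv:2103.17210.

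\bibitem{KOVW} R. V. Kohn, D. Onofrei, M. S. Vogelius, and M. I. Weinstein, Cloaking via change of variables for the Helmholtz equation, Comm. Pure Appl. Math., 63 (2010), 973--1016.

\bibitem{Leo} U. Leonhardt, Optical conformal mapping, Science, 312 (2006), 1777--1780.

\bibitem{Lev} B. M. Levitan, Inverse Sturm--Liouville Problems, VNU Science Press, 1987.

\bibitem{Mar} V. A. Marchenko, The Cauchy problem for the KdV equation with non-decreasing initial data, in What Is Integrability?, Springer, 1991, 273--318.

\bibitem{NIST} F. W. J. Olver, D. W. Lozier, R. F. Boisvert, and C. W. Clark, eds., NIST Handbook of Mathematical Functions, Cambridge University Press, 2010.

\bibitem{PSS} J. B. Pendry, D. Schurig, and D. R. Smith, Controlling electromagnetic fields, Science, 312 (2006), 1780--1782.

\bibitem{SD} F. Sun and Y. Deng, Existence and uniqueness of generalized polarization tensors vanishing structures, arXiv:2412.18809.

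\end{thebibliography}

\end{document}
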